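\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ev}[2]{\left\langle #1\right\rangle_{#2}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\eps}{\varepsilon}

\title{\bf A Near-Optimal Bias Bound for Many-Party Coin Flipping with Quantum Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In fair coin flipping, $n$ mutually distrustful parties must agree on a nearly unbiased bit within $r$ rounds, even if some of them cheat or stop responding. Two computationally bounded parties can achieve bias $O(1/r)$. With many classical parties, the $r^{-1/2}$ rate of the majority protocol is essentially the best possible. The classical proof inspects the state of the corrupted parties in every round, so it does not apply to quantum protocols, which can detect such inspections. In this paper, we show that quantum communication does not improve the rate. Every $r$-round quantum protocol with at least $C\log^6 r$ parties can be biased by $\Omega(1/(\sqrt r\log r))$ by a polynomial-size quantum adversary. The result is unconditional. The proof builds a monitor from measurements of random strengths that a protocol cannot evade by the quantum Zeno effect, and validates it against exchangeable groups of unmeasured parties.
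\end{abstract}

\section{Introduction}
Coin flipping \citep{blum} is a basic task in distributed cryptography and the standard test case for fairness. In its fair version, the honest parties must output a common bit even when the others abort. \citet{cleve} showed that without an honest majority, every $r$-round protocol can be efficiently biased by $\Omega(1/r)$. The majority protocol \citep{abcgm,cleve} has bias $O(n/\sqrt r)$ for $n$ parties.

The rate between these two bounds depends on $n$. Under cryptographic assumptions, \citet{mns} attain $O(1/r)$ for two parties, \citet{ht} nearly do so for three, and \citet{bhlt} improve on majority for up to about $\log\log r$ parties. In the other direction, \citet{bhmo} give an efficient attack with bias $1/(\sqrt r\,\mathrm{polylog}\,r)$ whenever $n\ge r^{\delta}$ for a fixed $\delta>0$. Their attack builds on the martingale argument of \citet{ci}.

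These attacks concern classical protocols, and quantum communication is known to remove related barriers. It permits Byzantine agreement in a constant expected number of rounds against an adaptive full-information adversary \citep{bh}, and secure computation from one-way functions \citep{bckm,glsv}. Kitaev's bound and its multiparty extension \citep{abdr} limit quantum coin flipping, but they use unbounded adversaries and so do not constrain computationally secure protocols. To our knowledge, it was not known whether a quantum protocol can have bias $\mathrm{poly}(n)/r$ against efficient adversaries.

In this paper, we answer this question in the negative. We prove a lower bound of $\Omega(1/(\sqrt r\log r))$ as soon as $n\ge C\log^6r$. For polylogarithmically many parties, this is within a polylogarithmic factor of what the classical majority protocol achieves.

Like \citet{bhmo}, we average the backup outputs of many subsets of parties and watch for a jump in the average. Two difficulties are specific to the quantum setting. The backup outputs of overlapping subsets do not commute, and a protocol can discover who is watching and then mislead them. We address the first by adapting the polynomial argument of \citet{razborov} for set disjointness. For the second, the main observation is that a protocol cannot identify a watcher of \emph{unknown strength} without risking an alarm. With enough independent watchers, it almost never identifies them all.

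Section~\ref{sec:method} describes the model and states the result. Section~\ref{sec:algorithm} constructs the monitor and states its properties, and Section~\ref{sec:conclusion} discusses limitations. All proofs are in the supplementary material.

\subsection{Notation}
Logarithms are to base two, $[r]=\{1,\dots,r\}$, and $\clip(x)=\max\{-1,\min\{1,x\}\}$. For an operator $X$ and a possibly unnormalized vector $v$, we write $\ev{X}{v}=\operatorname{Re}\langle v,Xv\rangle$. Functions of commuting Hermitian operators, including medians and indicators, are defined on their joint eigenspaces. Pointwise inequalities between such functions therefore hold as operator inequalities. The symbol $\E$ averages over the classical random choices made in constructing an attack.

\section{Method}\label{sec:method}
\subsection{Fair Quantum Coin Flipping}
Consider $n$ parties who start in a product pure state and communicate for $r$ synchronous rounds, using private quantum channels and a classical broadcast channel. We defer all internal measurements. In each round, every party applies a unitary circuit to the qubits it holds and then sends its messages. Each message register initially belongs to its sender and is sent once, either to another party or to a public board. Board registers are afterwards used only as controls in the computational basis, which is equivalent to measuring them.

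A party's circuit also takes as classical input the list of messages that failed to arrive, and it does not use the missing registers. After round $r$, each party applies a last circuit and measures an output in $\{-1,1\}$. The \emph{size} $s\ge n+r$ bounds the total number of gates and qubits.

An adversary corrupts a fixed set of parties and may deviate arbitrarily. As usual, it is \emph{rushing}: it receives the honest messages of a round before sending its own. The \emph{bias} of an honest party is the absolute value of its expected output.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $r\ge2$, $n\ge C\log^6r$ and
\[
\beta=\frac{c}{\sqrt r\,\log r}.
\]
For every $n$-party, $r$-round quantum protocol of size $s$, there is a quantum adversary of size at most $s^C$ under which either some honest party has bias at least $\beta$, or two honest parties disagree with probability at least $\beta^2$.
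\end{theorem}

The proof is in Appendix~\ref{app:main}. A coin-flipping protocol is required to have negligible disagreement probability, so for such a protocol the first alternative holds.

\begin{remark}[Dependence on the Number of Parties]
Fix $\delta>0$. Suppose that for all $n$ and $r$ there are efficient quantum protocols with bias at most $f(n)r^{-1/2-\delta}$, up to a negligible term, against polynomial-size adversaries. Taking $r=\lfloor2^{(n/C)^{1/6}}\rfloor$ in Theorem~\ref{thm:main} gives $f(n)\ge2^{\Omega(n^{1/6})}$. In particular, $f$ cannot be a polynomial.
\end{remark}

\begin{remark}[Number of Corruptions]
One may merge the parties into $n_0=\lceil C\log^6r\rceil$ blocks and treat each block as one party, whose output is that of its first member. The theorem then holds for an adversary that leaves at least $\lfloor n/n_0\rfloor$ parties honest.
\end{remark}

\subsection{Backup Observables}
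We work in the Heisenberg picture of the honest execution and denote the initial state by $\psi$. Consider the moment when the round-$t$ messages have been prepared but not delivered, and assign each private message to its recipient. For a set $S$ of parties, let $\cA_{S,t}$ be the algebra of operators on their memories and incoming messages, controlled by the board (including its round-$t$ entries).

For disjoint $S$ and $S'$, the algebras $\cA_{S,t}$ and $\cA_{S',t}$ commute. A rushing adversary that corrupts $S$ can act on $\cA_{S,t}$ before it decides which round-$t$ messages to deliver.

For $h\in S$ and $0\le t\le r$, let $B^h_{S,t}$ be the observable for the output of $h$ when the parties outside $S$ deliver rounds $1,\dots,t$ and nothing afterwards. It is a Hermitian unitary: run the remaining circuits of $S$, apply the Pauli $Z$ to the output qubit, and undo the circuits. This computation can begin either before round $t$ is delivered or after the messages of round $t+1$ are prepared. Hence
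\begin{equation}\label{eq:local}
B^h_{S,t-1},\ B^h_{S,t}\in\cA_{S,t}\qquad(t\in[r]).
\end{equation}
We write $B_{S,t}$ when $h$ is the first member $h(S)$ of $S$. The output of $h$ when nobody aborts is $W^h=B^h_{S,r}$. We set aside one party $o$ and write $W=W^o$.

Let $d=\lceil\log r\rceil$ and $m=49d^2$. From the parties other than $o$, we form disjoint \emph{groups}, each consisting of $m$ triples. A \emph{transversal} of a group contains one party from each triple. Every group $G$ receives an independent uniformly random transversal $U_G$, and its \emph{reading} is
\begin{equation}\label{eq:reading}
y^G_t=2^{-m}\sum_{S:\,S\cap U_G=\emptyset}B_{S,t},
\end{equation}
where the sum is over transversals of $G$. This is a Hermitian contraction that does not involve the parties of $U_G$. By \eqref{eq:local}, readings of distinct groups at times in $\{t-1,t\}$ commute.

Classically, one would now inspect the readings in every round. The next example shows why this is not enough.

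\begin{example}[Zeno Detection]\label{ex:zeno}
Suppose that a flag qubit starts in $|0\rangle$ and is rotated by $\pi/(2T)$ in each of $T$ rounds. Left alone, it ends in $|1\rangle$. If it is measured in every round, all outcomes are $0$ except with probability $O(1/T)$. This is interaction-free measurement \citep{ev,kwiat}. By making a jump in a reading conditional on such a flag, a protocol can test whether the reading is being watched, while the watcher sees nothing.
\end{example}

\section{Monitoring Algorithm}\label{sec:algorithm}
In this section, we define a class of efficient attacks and derive the consequences of assuming that all of them fail. Section~\ref{subsec:regular} gives the framework and Section~\ref{subsec:guard} gives the construction.

\subsection{Regular Attack Framework}\label{subsec:regular}
A \emph{regular measurement} in round $t$ has at most three outcomes, with Kraus operators $\sqrt{p_a(\mathbf y)}$. Here $\mathbf y$ lists readings of distinct groups at times in $\{t-1,t\}$. The probability vector $(p_a)$ is efficiently computable and $r^3$-Lipschitz in the maximum norm. All functions used below are explicit and meet these conditions for large $r$.

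A \emph{regular attack} follows the protocol with two exceptions. It makes at most two regular measurements per round, involving only corrupted parties. Depending on the outcomes, it may also silence all parties outside a set that contains the honest ones.

By Lemma~\ref{lem:efficient}, regular attacks can be implemented in polynomial size with statistical error $\beta^2/2$. If Theorem~\ref{thm:main} fails for a protocol and $r$ is large, the following therefore holds with $b=2\beta$.

\begin{assumption}\label{ass:fair}
The number $b$ satisfies $1/r\le b\le r^{-1/2}$. Under every regular attack, each honest party has bias at most $b$, and any two honest parties disagree with probability at most $b^2$.
\end{assumption}

\begin{definition}[Monitor]
A \emph{monitor} makes one regular measurement in each round, with outcomes \emph{continue}, \emph{alarm} and \emph{retire}. It stops measuring after either of the last two. If $N_t$ and $M_t$ are the Kraus operators for continuing and for an alarm, its survival and alarm vectors are
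\[
\phi_0=\psi,\qquad\phi_t=N_t\phi_{t-1},\qquad\kappa_t=M_t\phi_{t-1}.
\]
\end{definition}

Our first result says that when an alarm occurs, the groups that the monitor has not used agree with each other and do not jump.

\begin{proposition}\label{prop:agree}
Suppose that Assumption~\ref{ass:fair} holds. Let $G\ne G'$ be groups, and fix a monitor that uses neither of them. For $e,e'\in\{0,1\}$,
\[
\E_{U_G,U_{G'}}\sum_{t=1}^r\ev{\bigl|y^G_{t-e}-y^{G'}_{t-e'}\bigr|}{\kappa_t}\le65b.
\]
For any single round $t$, the same bound holds with $\phi_t$ in place of $\kappa_t$ and no sum.
\end{proposition}

The proof is in Appendix~\ref{app:agree}.

\subsection{Guards of Random Strength}\label{subsec:guard}
We use the parameters
\[
J=4d,\qquad L=72d(J+1)^2,\qquad\eps=1300(50J)^2b,
\]
and an odd integer $K=O(\log r)$ with $16K^2e^{-K/200}\le r^{-8}$. The construction has three steps.

\textit{\underline{Step I: Form Exchangeable Panels.}}
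A \emph{cell} $c$ is a pair of groups $(G_0,G_1)$, and its reading is $x^c_t=y_t^{G_{t\bmod2}}$. Because the two groups alternate, all the operators $x^c_{t-1},x^c_t$ commute in round $t$.

We take $K(1+L+J)$ disjoint cells and assign them uniformly at random to \emph{panels} of $K$ cells. There is one test panel $T$, there are guard panels $P_1,\dots,P_L$, and there are reference panels $R_1,\dots,R_J$. This requires $1+6mK(1+L+J)=O(\log^6r)$ parties.

\textit{\underline{Step II: Score the Spread.}}
For a panel $P$, let $w_{\alpha,t}(P)$ be the length of the shortest closed interval that contains both $x^c_{t-1}$ and $x^c_t$ for at least $\alpha K$ cells $c\in P$. This is a $2$-Lipschitz function of the readings. The guard and reference scores are
\begin{equation}\label{eq:scores}
\pi^g_t=\min\Bigl\{1,\Bigl(\frac{w_{0.7,t}(P_g)}{\eps}-1\Bigr)_+\Bigr\},
\qquad
\sigma^j_t=\min\Bigl\{1,\frac{w_{0.8,t}(R_j)}{\eps}\Bigr\}.
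\end{equation}

\textit{\underline{Step III: Measure at Random Strengths.}}
Each guard receives an independent strength $\lambda_g$, uniform on $\{1,2^{-1},\dots,2^{-J}\}$. The monitor never retires, and its Kraus operators are
\begin{equation}\label{eq:guard}
N_t=\prod_{g=1}^L(I-\lambda_g\pi^g_t),\qquad M_t=(I-N_t^2)^{1/2}.
\end{equation}
Algorithm~\ref{alg:guard} summarizes the procedure. It does not measure the test panel or the reference panels.

\begin{algorithm}[ht]
\caption{Random-Strength Guard}\label{alg:guard}
\begin{algorithmic}
\State Independently sample the transversals $U_G$, the panels and the strengths $\lambda_g$.
\For{$t=1,\dots,r$}
\State Prepare the corrupted parties' messages and receive the honest messages.
\State If there has been no alarm, perform the measurement \eqref{eq:guard}.
\State Deliver the prepared messages.
\EndFor
\end{algorithmic}
\end{algorithm}

The next two propositions say that this monitor rarely raises an alarm, and that its silence certifies a small spread on the test panel.

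\begin{proposition}\label{prop:rare}
Under Assumption~\ref{ass:fair} and for large $r$, Algorithm~\ref{alg:guard} satisfies $\E\sum_t\|\kappa_t\|^2\le1/10$.
\end{proposition}

\begin{proposition}\label{prop:cover}
For large $r$ and every $t\in[r]$, Algorithm~\ref{alg:guard} satisfies
\[
\E\bigl\|\mathbf 1\{w_{0.6,t}(T)>2\eps\}\,\phi_t\bigr\|\le r^{-2}.
\]
\end{proposition}

The proofs are in Appendices~\ref{app:rare} and~\ref{app:cover}. The median reading of the test panel thus moves from about $0$ to the outcome $\pm1$ in steps of size at most $2\eps$. Assumption~\ref{ass:fair} allows progress of only $O(\eps b)$ per round, which forces $r\eps b=\Omega(1)$. Appendix~\ref{app:main} makes this precise.

\section{Conclusion}\label{sec:conclusion}
We have shown that efficient adversaries can bias every quantum coin-flipping protocol with at least $C\log^6r$ parties by $\Omega(1/(\sqrt r\log r))$. With many parties, quantum communication therefore cannot improve the exponent of the majority protocol, whatever cryptographic assumptions are made.

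The result has two limitations. First, we have not determined the logarithmic factors, and our bound does not grow with $n$ beyond the threshold. Second, the adversary is non-uniform and corrupts all but an inverse polylogarithmic fraction of the parties. It also measures their registers, so it is not a fail-stop adversary. The quantum rate for a constant fraction of honest parties remains open.

\newpage
\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}
Section~\ref{app:proofs} proves the three propositions and the theorem. Section~\ref{app:lemmas} proves the four lemmas that they use.

\section{Proofs of Theorems and Propositions}\label{app:proofs}
We use two observations repeatedly. First, if $A$ is a Hermitian contraction, $X$ is Hermitian and $A_\pm=(I\pm A)/2$, then
\begin{equation}\label{eq:polar}
\ev{AX}{v}=\ev{X}{A_+v}-\ev{X}{A_-v}.
\end{equation}
Second, let $O,O'$ be the output observables of two honest parties on a branch $v$ of an attack. They commute and have eigenvalues $\pm1$. Hence $\|(O-O')v\|^2$ is four times the probability of reaching that branch and disagreeing. Under Assumption~\ref{ass:fair}, the sum of these quantities over disjoint branches is at most $(2b)^2$. We call this the \emph{agreement bound}.

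\subsection{Proof of Proposition~\ref{prop:agree}}\label{app:agree}
\begin{proof}
Put $A_t=\clip\bigl(r(y^G_{t-e}-y^{G'}_{t-e'})\bigr)$. Since $|x|\le x\clip(rx)+1/r$ and $1/r\le b$, the sum to be bounded is at most
\[
b+\sum_t\ev{A_t(y^G_{t-e}-W)}{\kappa_t}-\sum_t\ev{A_t(y^{G'}_{t-e'}-W)}{\kappa_t}.
\]
By symmetry, it suffices to fix $U_{G'}$ and show that
\begin{equation}\label{eq:onesided}
\Bigl|\E_{U_G}\sum_t\ev{A_t(y^G_{t-e}-W)}{\kappa_t}\Bigr|\le32b.
\end{equation}

Write $A_t^U$ for $A_t$ when $U_G=U$. For transversals $U,S$ of $G$, define
\[
u_U=\bigoplus_tA_t^U\kappa_t,\qquad v_S=\bigoplus_t(B_{S,t-e}-W)\kappa_t.
\]
The vectors $\kappa_t$ do not depend on $U$, so $v_S$ depends only on $S$. Moreover, $\|u_U\|\le1$ and $\|v_S\|\le2$.

Suppose that $h\in U\cap S$. Neither the monitor nor $A_t^U$ involves $h$, so we may leave only $h$ honest and proceed as follows. Fix a sign and run the monitor. On an alarm in round $t$, make the two-outcome measurement whose first Kraus operator is $(A_t^U)_\pm$.

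We compare two regular attacks. The first never aborts. The second, on the first outcome, makes $t-e$ the last round delivered by the parties outside $S$. The expected outputs of $h$ under these attacks differ by
\[
\sum_t\ev{B^h_{S,t-e}-W^h}{(A_t^U)_\pm\kappa_t},
\]
which is therefore at most $2b$ in absolute value. By \eqref{eq:polar},
\begin{equation}\label{eq:hit}
\Bigl|\sum_t\ev{A_t^U(B^h_{S,t-e}-W^h)}{\kappa_t}\Bigr|\le4b.
\end{equation}

Next, run the monitor without the additional measurement. Leaving $h$ and $h(S)$ honest and aborting as above on every alarm, the agreement bound gives
\[
\Bigl\|\bigoplus_t(B^h_{S,t-e}-B_{S,t-e})\kappa_t\Bigr\|\le2b.
\]
Leaving $h$ and $o$ honest and never aborting gives $\|\bigoplus_t(W^h-W)\kappa_t\|\le2b$. Together with \eqref{eq:hit}, these show that
\[
|\operatorname{Re}\langle u_U,v_S\rangle|\le8b\qquad\text{whenever }U\cap S\ne\emptyset.
\]

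Apply Lemma~\ref{lem:disjoint} to $u_U$ and $v_S/2$. The mean of $\operatorname{Re}\langle u_U,v_S\rangle$ over disjoint pairs is then at most $24b+8/r\le32b$ in absolute value. By \eqref{eq:reading}, this is \eqref{eq:onesided}.

For the last assertion, relabel the outcomes of the monitor. Replace every alarm by retirement, and replace the outcome ``continue'' in round $t$ by an alarm. The only nonzero alarm vector of the new monitor is $\phi_t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rare}}\label{app:rare}
\begin{proof}
We weaken the monitor in $J$ stages, using one new reference panel at each stage. For $0\le j\le J$, define
\[
\gamma^j_t=(I-N_t)\prod_{i=1}^j(I-\sigma^i_t/2),\qquad N^j_t=I-\gamma^j_t,\qquad M^j_t=\bigl(I-(N^j_t)^2\bigr)^{1/2}.
\]
Let $\phi^j_t$ and $\kappa^j_t$ be the vectors of this monitor. Monitor $0$ is Algorithm~\ref{alg:guard}, and monitor $j$ does not use $R_{j+1}$.

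We first compare consecutive monitors, in the manner of the quantum union bound \citep{gao}. The difference $\xi_t=\phi^{j+1}_t-\phi^j_t$ satisfies
\[
\xi_t=N^{j+1}_t\xi_{t-1}+(N^{j+1}_t-N^j_t)\phi^j_{t-1}.
\]
On a joint eigenspace of the round-$t$ cell readings, let $\nu,\nu',\sigma$ be the values of $N^j_t,N^{j+1}_t,\sigma^{j+1}_t$. Then
\[
\nu'-\nu=\frac{(1-\nu)\sigma}{2},\qquad1-\nu'^2\ge1-\nu'\ge\frac{1-\nu}{2}.
\]
For vectors $\xi,\phi$ in this eigenspace, the Cauchy--Schwarz inequality gives
\[
\|\nu'\xi+(\nu'-\nu)\phi\|^2
\le\|\xi\|^2+\frac{(\nu'-\nu)^2}{1-\nu'^2}\|\phi\|^2
\le\|\xi\|^2+\frac{(1-\nu^2)\sigma}{2}\|\phi\|^2.
\]
If $\nu'=1$, then $\nu=1$ and the fraction is read as zero. Summing over eigenspaces and rounds yields
\begin{equation}\label{eq:hybrid}
\|\phi^{j+1}_r-\phi^j_r\|^2\le\frac12\sum_t\ev{\sigma^{j+1}_t}{\kappa^j_t}.
\end{equation}

Fix a cell $c_1\in R_{j+1}$. Markov's inequality, applied to intervals centered at $x_t^{c_1}$, gives
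\[
w_{0.8,t}(R_{j+1})\le\frac{10}{K}\sum_{c\in R_{j+1}}\bigl(|x^c_t-x^{c_1}_t|+|x^c_{t-1}-x^{c_1}_t|\bigr).
\]
For each parity of $t$, each difference is either zero or a difference between the readings of two fixed distinct groups. Monitor $j$ uses neither group. By Proposition~\ref{prop:agree} and \eqref{eq:scores},
\[
\E\sum_t\ev{\sigma^{j+1}_t}{\kappa^j_t}\le\frac{10\cdot2\cdot2\cdot65b}{\eps}=\frac{2600b}{\eps}.
\]
Thus \eqref{eq:hybrid} and the choice of $\eps$ give $\E\|\phi^{j+1}_r-\phi^j_r\|\le1/(50J)$.

It remains to compare monitor $J$ with the honest execution. Let $\Pi_t$ project onto the event that $w_{0.7,t}(P_g)>w_{0.8,t}(R_j)$ for some $g$ and $j$. The joint distribution of the cell readings in $\psi$ does not depend on the assignment of cells to panels. Lemma~\ref{lem:split} therefore gives $\E\|\Pi_t\psi\|^2\le LJr^{-8}$.

Outside this event, if some guard score is positive, then all reference scores equal one. Hence $0\le\gamma^J_t\le2^{-J}I+\Pi_t$, and these operators commute. Since each $N^J_t$ is a contraction,
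\[
\E\|\phi^J_r-\psi\|\le\sum_t\E\|\gamma^J_t\psi\|\le r^{-3}(1+\sqrt{LJ})=o(1).
\]
We conclude that $\E\|\phi_r-\psi\|\le1/50+o(1)$. The result follows from
\[
\sum_t\|\kappa_t\|^2=1-\|\phi_r\|^2\le2\|\phi_r-\psi\|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cover}}\label{app:cover}
\begin{proof}
Call a guard \emph{weak} if its strength is $2^{-J}$. Let $\widetilde\phi_t$ be the survival vector obtained by setting the strengths of all weak guards to zero. Then $\|\phi_t-\widetilde\phi_t\|\le rL2^{-J}\le Lr^{-3}$.

Let $\Pi$ project onto the event that $w_{0.6,t}(T)>w_{0.7,t}(P_g)$ for some weak guard $g$. Condition on the strengths, on the transversals, and on the panels of the guards that are not weak. This fixes $\widetilde\phi_t$, while the remaining cells are still assigned uniformly at random. Lemma~\ref{lem:split} gives $\E\|\Pi\widetilde\phi_t\|^2\le Lr^{-8}$.

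Outside this event, $w_{0.6,t}(T)>2\eps$ implies $\pi^g_t=1$ for every weak guard. Therefore
\[
\bigl\|\mathbf 1\{w_{0.6,t}(T)>2\eps\}\phi_t\bigr\|
\le\Bigl\|\prod_{g\text{ weak}}\pi^g_t\,\phi_t\Bigr\|+\|\Pi\widetilde\phi_t\|+Lr^{-3}.
\]
Apply Lemma~\ref{lem:zeno} conditionally on the panels and transversals. The first term has mean square at most $e^{-8d}\le r^{-8}$. The total expectation is thus at most $(1+\sqrt L)r^{-4}+Lr^{-3}$, which is below $r^{-2}$ for large $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}
\begin{proof}
We may assume that $r$ is large, by adding idle rounds and adjusting the constants. It suffices to show that Assumption~\ref{ass:fair} implies $b\ge c_0/(\sqrt r\log r)$ for an absolute constant $c_0>0$. Any $c<c_0/2$ then gives a contradiction.

Run Algorithm~\ref{alg:guard}. Let $z_t$ be the median of $\{x^c_t:c\in T\}$, and let $Y_t=x_t^{c_*}$ for one cell $c_*\in R_1$. The operators $z_{t-1},z_t,Y_t,N_t,M_t$ all commute. At least half of the test readings lie on each side of their median, so for $e\in\{0,1\}$,
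\begin{equation}\label{eq:median}
|z_{t-e}-Y_t|\le\frac2K\sum_{c\in T}|x^c_{t-e}-Y_t|.
\end{equation}
The same inequality holds for $|z_0-Y_0|$.

For a party $h$ outside the guard panels, define
\[
V^h_r=W^h,\qquad V^h_{t-1}=N_tV^h_tN_t+M_tW^hM_t.
\]
The Hermitian contraction $V^h_t$ gives the expected output of $h$ when the monitor keeps running after round $t$ and nobody aborts. Write $V_t=V^o_t$, and consider the potential
\[
f_t=\ev{z_tV_t-\tfrac12z_t^2}{\phi_t}.
\]
Put $\Delta_t=z_t-z_{t-1}$ and $\bar z_t=(z_t+z_{t-1})/2$. Because $z_{t-1}$ commutes with $N_t$ and $M_t$,
\[
f_{t-1}=\ev{z_{t-1}V_t-\tfrac12z_{t-1}^2}{\phi_t}+\ev{z_{t-1}W-\tfrac12z_{t-1}^2}{\kappa_t}.
\]
It follows that
\begin{equation}\label{eq:step}
f_t-f_{t-1}\le\ev{\Delta_t(V_t-\bar z_t)}{\phi_t}+\tfrac32\|\kappa_t\|^2.
\end{equation}

\emph{Progress in one round.}
Let $A=\clip(\Delta_t/(2\eps))$. An interval containing both readings of at least $0.6K$ test cells contains both medians, so $|\Delta_t|\le w_{0.6,t}(T)$. By Proposition~\ref{prop:cover},
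\begin{equation}\label{eq:clip}
\E\|(\Delta_t-2\eps A)\phi_t\|\le2r^{-2}.
\end{equation}

Let $B_{S,t}$ be one of the terms averaged in $Y_t$, and leave only $h=h(S)$ honest. Fix a sign and run the monitor. If it survives round $t$, make the two-outcome measurement whose first Kraus operator is $A_\pm$. On the first outcome, either keep monitoring or silence the parties outside $S$ after round $t$. On the other outcome, keep monitoring. Comparing these two regular attacks and using \eqref{eq:polar} gives
\[
\bigl|\ev{A(V^h_t-B_{S,t})}{\phi_t}\bigr|\le4b.
\]

Let $\mathcal U$ be the isometry that performs the monitor's measurements after round $t$ and records their outcomes. Then $V^h_t-V_t=\mathcal U^\dagger((W^h-W)\otimes I)\mathcal U$. The agreement bound for the monitor alone therefore gives $\|(V^h_t-V_t)\phi_t\|\le2b$. Averaging over $S$, we obtain
\[
\bigl|\ev{A(V_t-Y_t)}{\phi_t}\bigr|\le6b.
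\]
Also, $A$ commutes with $Y_t-\bar z_t$. By \eqref{eq:median} and Proposition~\ref{prop:agree},
\[
\E\bigl|\ev{A(Y_t-\bar z_t)}{\phi_t}\bigr|\le\E\ev{|Y_t-\bar z_t|}{\phi_t}\le130b.
\]
Combining these two bounds with \eqref{eq:clip} gives
\[
\E\ev{\Delta_t(V_t-\bar z_t)}{\phi_t}\le272\eps b+4r^{-2}.
\]
We sum \eqref{eq:step} over $t$ and use Proposition~\ref{prop:rare} to get
\begin{equation}\label{eq:total}
\E(f_r-f_0)\le272\,r\eps b+\frac4r+\frac3{20}.
\end{equation}

\emph{The final value.}
Each $x^c_r$ is an average of final outputs $W^h$, and these commute with $W$. The median inequality and the agreement guarantee give $\ev{|z_r-W|}{\phi_r}\le4b^2$. Since $W^2=I$,
\[
z_rW-\tfrac12z_r^2=\tfrac12I-\tfrac12(z_r-W)^2\ge\tfrac12I-|z_r-W|.
\]
Hence $\E f_r\ge9/20-4b^2$, by Proposition~\ref{prop:rare}.

\emph{The initial value.}
The operators $z_0$ and $Y_0$ act on the initial qubits of disjoint sets of parties, so they are independent in the product state $\psi$. An abort at the start shows that $|\ev{Y_0}{\psi}|\le b$. Jensen's inequality gives
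\[
\ev{|z_0|}{\psi}\le\ev{|z_0-Y_0|}{\psi}+b.
\]
Apply Proposition~\ref{prop:agree} to the monitor with $M_1=I$, taking $e=e'=1$. With the median inequality, this gives $\E\ev{|z_0|}{\psi}\le131b$. Therefore $\E f_0\le\E\|z_0\psi\|\le\sqrt{131b}$.

Since $b\le r^{-1/2}$, inequality \eqref{eq:total} now gives $272\,r\eps b\ge3/10-o(1)$. Substituting $\eps=1300(50J)^2b$ and $J=4\lceil\log r\rceil$ yields $b\ge c_0/(\sqrt r\log r)$.
\end{proof}

\section{Technical Lemmas}\label{app:lemmas}
The first lemma adapts the method of \citet{razborov}, which approximates averages of a bounded Gram matrix by a low-degree polynomial.

\begin{lemma}\label{lem:disjoint}
Let $m=49d^2$ for a positive integer $d$, and let $u_U,v_S$ be vectors of norm at most one, indexed by $U,S\in\{1,2,3\}^m$. Suppose that $|\operatorname{Re}\langle u_U,v_S\rangle|\le\delta$ whenever $U$ and $S$ agree in some coordinate. Then the mean $\mu$ of $\operatorname{Re}\langle u_U,v_S\rangle$ over pairs that differ in every coordinate satisfies $|\mu|\le3\delta+4\cdot2^{-d}$.
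\end{lemma}

\begin{proof}
For $\rho\in[-1/2,1/2]$, draw $U$ uniformly. Independently for each $i$, set $S_i=U_i$ with probability $p=(1+2\rho)/3$, and otherwise choose one of the other two values uniformly. Let $F(\rho)$ be the mean of $\operatorname{Re}\langle u_U,v_S\rangle$.

The one-coordinate kernel has eigenvalue $\rho$ on mean-zero functions. Expanding $u$ and $v$ in a product orthonormal basis gives $F(\rho)=\sum_ka_k\rho^k$, where $\sum_k|a_k|\le1$ by Parseval's identity and Cauchy--Schwarz. Its truncation $F_d$ at degree $d$ is thus within $2^{-d}$ of $F$ on $[-1/2,1/2]$.

We have $F(-1/2)=\mu$ and $|F(\rho)|\le\delta+(1-p)^m|\mu|$. On the interval $[-1/2+6/m,\,1/2]$ we have $p\ge4/m$, and so
\[
|F_d|\le\delta+e^{-4}|\mu|+2^{-d}.
\]
By Chebyshev's extremal inequality, a degree-$d$ polynomial bounded by one on $[-1,1]$ is bounded at distance $x$ from that interval by $T_d(1+x)\le e^{d\sqrt{2x}}$. After rescaling our interval to $[-1,1]$, the point $-1/2$ is at distance at most $24/m$, so the growth factor is at most $e$. Therefore
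\[
|\mu|\le2^{-d}+e\bigl(\delta+e^{-4}|\mu|+2^{-d}\bigr).
\]
Rearranging proves the claim.
\end{proof}

The second lemma rules out the evasion in Example~\ref{ex:zeno}. Tensoring a positive semidefinite certificate is the device behind parallel repetition for quantum interactive proofs \citep{kw}. Here the certificate is explicit.

\begin{lemma}\label{lem:zeno}
For each round $t$, let $\pi^1_t,\dots,\pi^L_t$ be fixed commuting Hermitian operators with spectrum in $[0,1]$. Let $\lambda_1,\dots,\lambda_L$ be independent and uniform on $\{2^{-j}:0\le j\le J\}$. Starting from a fixed unit vector $\phi_0$, define $\phi_t=\prod_g(I-\lambda_g\pi^g_t)\phi_{t-1}$. Then for every $t\ge1$,
\[
\E\Bigl\|\prod_{g:\,\lambda_g=2^{-J}}\pi^g_t\,\phi_t\Bigr\|^2\le(1-\theta)^L,\qquad\theta=\frac1{9(J+1)^2}.
\]
\end{lemma}

\begin{proof}
On $\mathbb C^{J+1}$, with basis $e_0,\dots,e_J$, define a positive definite matrix $Q$ by
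\[
v^\dagger Qv=(1-\theta)\sum_{j=0}^J|v_j|^2+\frac19\sum_{j=0}^{J-1}|v_j-v_{j+1}|^2.
\]
For $x\in[0,1]$, let $D_x=\operatorname{diag}(1-2^{-j}x)$, and let $F_x$ be $D_x$ with its last entry multiplied by $x$. We claim that
\begin{equation}\label{eq:certificate}
D_xQD_x\preceq Q\qquad\text{and}\qquad F_x^2\preceq Q.
\end{equation}

For the first inequality, put $a_j=2^{-j}x$. The diagonal terms of $v^\dagger(Q-D_xQD_x)v$ contribute at least $\frac12\sum_ja_j|v_j|^2$. Since $a_j=2a_{j+1}$, the off-diagonal terms have total absolute value at most
\[
\frac19\sum_{j<J}(a_j+a_{j+1})\bigl(|v_j|^2+|v_{j+1}|^2\bigr)\le\frac19\Bigl(\frac32+3\Bigr)\sum_ja_j|v_j|^2=\frac12\sum_ja_j|v_j|^2.
\]

For the second inequality, take $k=J$ if $x\le1/2$ and $k=0$ otherwise. Then $F_x^2\preceq I-\frac34e_ke_k^\dagger$. Cauchy--Schwarz along the path $0,\dots,J$ gives
\[
\|v\|^2\le(J+1)^2\Bigl(|v_k|^2+\sum_{j<J}|v_j-v_{j+1}|^2\Bigr).
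\]
Hence $I-\frac34e_ke_k^\dagger\preceq Q$, which proves \eqref{eq:certificate}.

Now collect all choices of strengths $\lambda_g=2^{-j_g}$ in the vector
\[
\Phi_t=(J+1)^{-L/2}\sum_{j_1,\dots,j_L}e_{j_1}\otimes\cdots\otimes e_{j_L}\otimes\phi_t(j_1,\dots,j_L).
\]
On the joint eigenspace where $\pi^g_t=x_g$ for all $g$, round $t$ acts as $\bigotimes_gD_{x_g}$. Tensor products preserve the order of positive semidefinite matrices. By the first inequality in \eqref{eq:certificate}, the quantity $\ev{Q^{\otimes L}\otimes I}{\Phi_t}$ is therefore nonincreasing in $t$. Its initial value is $(1-\theta)^L$.

The expectation in the lemma is the squared norm of the vector obtained from $\Phi_{t-1}$ by applying $\bigotimes_gF_{x_g}$ on each joint eigenspace. By the second inequality in \eqref{eq:certificate}, it is at most $\ev{Q^{\otimes L}\otimes I}{\Phi_{t-1}}\le(1-\theta)^L$.
\end{proof}

The third lemma is the random-split argument of \citet{vc}, applied to intervals.

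\begin{lemma}\label{lem:split}
Fix two real readings for each of $2K$ cells, and split the cells uniformly into panels $P,P'$ of size $K$. For $0<\alpha\le0.9$,
\[
\Pr\bigl(w_\alpha(P)>w_{\alpha+0.1}(P')\bigr)\le16K^2e^{-K/200}.
\]
\end{lemma}

\begin{proof}
Say that an interval covers a cell if it contains both of its readings. On the stated event, some interval with endpoints among the $4K$ readings covers a fraction of $P'$ that exceeds the covered fraction of $P$ by at least $0.1$. The fraction for $P'$ then exceeds its mean by at least $0.05$. By the inequality of \citet{hoeffding} for sampling without replacement, this has probability at most $e^{-2K(0.05)^2}$ for a fixed interval. There are at most $(4K)^2$ intervals.
\end{proof}

\begin{lemma}\label{lem:efficient}
A regular attack can be implemented with statistical error $\delta$ by a quantum circuit of size polynomial in $s/\delta$.
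\end{lemma}

\begin{proof}
The adversary can apply $B_{S,t}$ or $B_{S,t-1}$, controlled on a description of $S$, with $\mathrm{poly}(s)$ gates. Preparing the uniform superposition over the transversals in \eqref{eq:reading} gives a block encoding of the reading $y$. Given a block encoding, Hamiltonian simulation implements controlled $e^{i\tau y}$ to error $\zeta$ with $\mathrm{poly}(\tau,\log(1/\zeta))$ calls \citep{lc}. Phase estimation thus determines an eigenvalue to accuracy $\zeta$, with failure probability $\zeta$, in size $\mathrm{poly}(s/\zeta)$.

To implement a regular measurement, estimate its at most $n$ commuting readings coherently. Then prepare $\sum_a\sqrt{p_a(\widetilde{\mathbf y})}\,|a\rangle$ from the estimates $\widetilde{\mathbf y}$, and undo the estimation. On each joint eigenspace, the result differs from the ideal isometry by $O(\sqrt{n\zeta}+\sqrt{r^3\zeta})$. Apart from the simulation error, which can be made as small, both maps preserve the joint eigenspaces. The same bound therefore holds in operator norm. The errors add over at most $2r$ measurements, so an inverse polynomial value of $\zeta$ suffices.
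\end{proof}
\end{document}
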